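\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\e}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{\|#1\|_{\infty,2}}
\newcommand{\ovt}{\mathbin{\overline\otimes}}

\begin{document}

\title{Property (T), ultraproducts, and axiomatizability}
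\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that property (T) passes from an ultraproduct to its coordinates: an irreducible property (T) subfactor of an ultraproduct of II$_1$ factors $M_i$ is contained in an essentially unique ultraproduct of irreducible property (T) subfactors of the $M_i$. This is an analogue for II$_1$ factors of Shalom's theorem that property (T) is an open condition. It follows that the II$_1$ factors having no irreducible property (T) subfactor form a $\forall\exists$-axiomatizable class. In particular, every II$_1$ factor that is elementarily equivalent to a property (T) factor, or to a matrix ultraproduct, contains an irreducible property (T) subfactor. The proof is an iteration that turns an approximate spectral gap, valid in all correspondences, into an exact subfactor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

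Goldbring, Hart and Sinclair \cite{GHS} showed that a II$_1$ factor $N$ has property (T) exactly when central vectors are definable in the theory of $N$-$N$ correspondences. The language of that theory names every element of $N$, so the algebra is held fixed. This leaves open what the first-order theory of $N$ itself knows about property (T). The property is not preserved by elementary equivalence, since it forces separability, and one might expect that nothing with property (T) need survive in another model of the theory. We show that a property (T) subfactor always survives.

For groups, the relevant result is due to Shalom \cite{Sha}: a marked group that is close enough to a Kazhdan group is Kazhdan. Its proof rests on the fact that the nearby group satisfies finitely many relations exactly. A tuple in a tracial von Neumann algebra whose moments are close to those of a Kazhdan tuple need not satisfy any relation, and it can generate an algebra without property (T). The correct statement turns out to be that it lies \emph{near} a property (T) subfactor. Recall that $P\subseteq M$ is irreducible if $P'\cap M=\C$.

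\begin{thm*}
Let $(M_i)$ be a sequence of II$_1$ factors, let $\cU$ be a nonprincipal ultrafilter on $\mathbf N$, and let $N\subseteq\prod_\cU M_i$ be an irreducible subfactor with property (T). Then, for $\cU$-almost every $i$, there is an irreducible subfactor $P_i\subseteq M_i$ with property (T) such that $N\subseteq\prod_\cU P_i$. Moreover, $\prod_\cU P_i$ is the smallest ultraproduct of subalgebras of the $M_i$ that contains $N$.
\end{thm*}

Nothing is assumed about the $M_i$. Irreducibility cannot simply be deleted, as $L(\SL_3(\Z))$ embeds into $\mathcal R^\cU$ while $\mathcal R$ has no II$_1$ subfactor with property (T). As a consequence of the theorem, the absence of an irreducible property (T) subfactor is expressed by a set of first-order sentences.

The closest earlier results are those of Peterson \cite{Pet} and of Alekseev, Liu and Thom \cite{ALT}. Peterson proved that free group factors are neither elementarily equivalent to property (T) factors nor pseudomatricial. To do so, he showed that a property (T) subfactor of $L(\mathbb F_n)^\cU$ with factorial relative commutant lies in an ultraproduct of matrix algebras. His method extends to tensor products of factors with a weakly coarse malleable deformation, and he conjectured the same conclusion under the Haagerup property. Our theorem needs no deformation and accounts for both inequivalences at once. Alekseev, Liu and Thom, following Kun's work on sofic approximations \cite{Kun}, proved that the relative commutant of a tuple with spectral gap in a matrix ultraproduct is an ultraproduct of subalgebras. Their argument selects projections of minimal rank, and the algebras it produces are finite-dimensional. The algebras $P_i$ above are not amenable, so they cannot be assembled from finite-dimensional pieces, and a different construction is needed.

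Several ingredients of our construction have precedents. We use an approximate form of the Choi--Effros product \cite{CE}; Kitaev \cite{Kit} studied such products for maps on matrix algebras that are almost idempotent in the completely bounded norm. Correcting an almost multiplicative map by averaging its Stinespring projection and taking a spectral cut goes back to Christensen \cite{Chr}; see also \cite{DOT}. There one averages over an algebra or group given in advance, whereas here the algebra has to be constructed. The passage between correspondences and inclusions through semicircular systems is as in \cite{Tan}.

In Section 2, we collect background and introduce $\e$-systems, which record an approximate spectral gap in all extensions of a factor. Section 3 is the technical heart of the paper: we show that an $\e$-system is close to an $\e/2$-system. In Section 4, we iterate this to produce a property (T) subfactor, and we prove the theorem above. In Section 5, we draw the model-theoretic consequences. We assume familiarity with II$_1$ factors \cite{AP} and, in Section 5, with their model theory \cite{FHS2,FHS3}.

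\section{Correspondences and approximate spectral gap}

\subsection{Reminders}

A vector $\xi$ in a $B$-$B$ correspondence is \textbf{$K$-bounded} if $\ip{a\xi}{\xi}$ and $\ip{\xi a}{\xi}$ are at most $K\tau(a)$ for all $a\in B_+$. A II$_1$ factor has \textbf{property (T)} if for each $\e>0$ there are a finite set $F$ and $\delta>0$ such that every tracial vector that $\delta$-commutes with $F$ is within $\e$ of a central vector. This agrees with the definition of Connes and Jones; see \cite[Section 5]{GHS} and \cite[Section 14.5]{AP}. Property (T) passes to amplifications.

For a tuple $u=(u_1,\dots,u_k)$ of unitaries, set
\[
S_u(\xi):=\frac12\xi+\frac1{4k}\sum_{j=1}^k(u_j\xi u_j^*+u_j^*\xi u_j).
\]

\begin{fact}[{\cite[Proposition 1]{CJ}}]\label{CJ}
If $N$ is a II$_1$ factor with property (T), then there are a tuple $u$ of unitaries in $N$ and $\kappa\in(0,1)$ such that, in every $N$-$N$ correspondence, $\ip{(1-S_u)\xi}{\xi}\geq\kappa\|\xi\|^2$ whenever $\xi$ is orthogonal to the central vectors.
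\end{fact}

Such a tuple generates $N$, as one sees from the Jones projection onto $W^*(u)$.

\begin{fact}[\cite{Shl}]\label{semi}
Let $H$ be a correspondence over a tracial von Neumann algebra $B$. There are a tracial von Neumann algebra $Q\supseteq B$ and an isometric bimodule map $s:H\to L^2(Q)$ such that $s(\xi)\in Q$ and $\|s(\xi)\|\leq2\sqrt K$ whenever $\xi$ is $K$-bounded.
\end{fact}

Here $s(\xi)=\ell(\xi)+\ell(\bar\xi)^*$ on the full Fock space of $H\oplus\overline H$. We also need the little Grothendieck inequality of Pisier and Haagerup.

\begin{fact}[\cite{Haa}]\label{GT}
If $\Phi$ is a weak*-to-weak continuous linear map from a von Neumann algebra to a Hilbert space, then there are normal states $\varphi,\psi$ with $\|\Phi(b)\|^2\leq\|\Phi\|^2(\varphi(b^*b)+\psi(bb^*))$ for all $b$.
\end{fact}

\subsection{Extensions and systems}

Until Theorem \ref{lift}, fix a II$_1$ factor $M$. An \textbf{extension} is a tracial von Neumann algebra $Q\supseteq M$, and $Q$ always denotes an arbitrary one. Set $Q^\infty:=Q\ovt B(\ell^2)$, and identify $Q$ with the upper left corner. All the norms $\|\cdot\|_r$ refer to the trace $\Tr$ on $Q^\infty$ that extends the trace of $Q$. We write $E:Q^\infty\to M^\infty$ for the expectation and, for a finite projection $p\in M^\infty$, we set $Q_p:=pQ^\infty p$. Since $M$ is a factor, every tracial extension of $M_p$ has the form $Q_p$.

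Any finitely many extensions sit in their free product over $M$. If $Q_0,Q_1,Q_2$ are free over $M$ and $a_j\in Q_j^\infty$, then
\begin{equation}\label{free}
E_{Q_0}(a_1)=E(a_1),\qquad E_{Q_0}(a_1a_0a_2)=E(a_1)a_0E(a_2).
\end{equation}

For a finite family $k=(k_i)$ in some $M_p$, define $T_k(b):=\sum_ik_i^*bk_i$ on every $Q^\infty$. We put $\|k\|_r^r:=\sum_i\|k_i\|_r^r$ and $[k,b]:=([k_i,b])_i$. For maps defined on all extensions, let
\[
\tn{T}:=\sup\{\|Tb\|_2 : Q\text{ an extension},\ b\in Q^\infty,\ \|b\|\leq1\}.
\]
If $\sum k_i^*k_i\leq L$ and $\sum l_i^*l_i\leq L$, then
\begin{equation}\label{kraus}
\tn{T_k-T_l}\leq2\sqrt L\,\|k-l\|_2.
\end{equation}
Call $k$ \textbf{symmetric} if the adjoint permutes it. If $k$ is symmetric and $\sum k_i^*k_i\leq p$, then $T_k$ is self-adjoint on $L^2$ and contractive for $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Expanding the squares gives
\begin{equation}\label{energy}
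\|[k,b]\|_2^2\leq2\ip{(1-T_k)b}{b},
\end{equation}
with equality when $\sum k_i^*k_i=p$ and $b\in Q_p$.

\begin{defn}
Let $p\in M^\infty$ be a projection with $\frac12\leq\Tr p\leq2$. An \textbf{$\e$-system on $p$} is a map $T=T_k$, with $k$ a symmetric family in $M_p$, such that:
\begin{enumerate}
\item[(S1)] $Tp\leq p$ and $\Tr(p-Tp)\leq\e^2$;
\item[(S2)] $T$ is a positive operator on each $L^2(Q_p)$, and $\ip{T(1-T)b}{b}\leq\e^2$ for all contractions $b\in Q_p$;
\item[(S3)] $\dist_2(Tb,\C p)\leq\e$ for all contractions $b\in M_p$.
\end{enumerate}
The system is \textbf{unital} if $Tp=p$. It is \textbf{$t$-sharp} if $\tn{T-T^2}\leq t^{480}\e$ and $\dist_2(Tb,\C\,Tp)\leq t^{480}\e$ for all contractions $b\in M_p$.
\end{defn}

Every $\e$-system satisfies $\tn{T-T^2}\leq\e$, so sharpness says that $T$ is idempotent to a higher order. The exponent $480$ only serves to keep later exponents integral. We write $A\lesssim B$ if $A\leq CB$ for an absolute constant $C$. ``Small'' means below an absolute constant. No constant depends on $M$, on $Q$, or on the size of a family.

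\section{Improving a system}

The goal of this section is the following.

\begin{prop}\label{halve}
Let $T$ be a unital $\e$-system on $p$, where $\frac34\leq\Tr p\leq\frac32$ and $\e$ is small. Then there is a unital $\e/2$-system $T'$, on some projection $p'$, with $\tn{T-T'}\leq\e^{1/3}$.
\end{prop}

We first make $T$ sharp. The range of a sharp system is an algebra for the Choi--Effros product, up to errors much smaller than $\e$. Averaging in $L^4$ then gives a representation of this approximate algebra of comparable accuracy. Averaging in $L^2$ gives operators that commute with the representation, and these define $T'$.

\subsection{Sharpening}

\begin{lem}\label{sharpen}
Let $T$ be as in Proposition \ref{halve} and set $\hat\e:=\e\log(1/\e)$. There is an $\e^{1/2400}$-sharp $\hat\e$-system $\hat T$ on a projection $r\leq p$ such that $\Tr(p-r)\lesssim\e^2$ and $\tn{T-\hat T}\lesssim\hat\e$.
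\end{lem}

\begin{proof}
Let $\tau_p:=\Tr/\Tr p$. By (S3), the map $b\mapsto Tb-\tau_p(b)p$ from $M_p$ to $L^2(M_p)$ has norm at most $\e$. Let $h$ be the density of the functional $\varphi+\psi$ given by Fact \ref{GT}, and let $r\leq p$ be the spectral projection of $h$ for $[0,(10\e)^{-2}]$. Then $\Tr(p-r)\leq200\e^2$, and
\[
\|Tb-\tau_p(b)p\|_2\leq\tfrac17\|b\|_2\qquad(b\in M_r).
\]
Set $A(b):=rT(rbr)r$. This is given by a symmetric family and is positive on $L^2$. We have $\tn{A-T}\lesssim\e$ and $\Tr(r-Ar)\lesssim\e^2$. For contractions $b\in Q_r$,
\begin{equation}\label{Aen}
\ip{A(1-A)b}{b}=\ip{T(1-T)b}{b}+\|Tb-rT(b)r\|_2^2\lesssim\e^2.
\end{equation}
By Fact \ref{semi}, it follows that $\ip{A(1-A)\xi}{\xi}\lesssim K\e^2$ for every $K$-bounded vector $\xi$ in an $M_r$-$M_r$ correspondence.

On $L^2(M_r)$, the operator $A$ is within $\frac17$ of the rank one operator $b\mapsto\tau_p(b)r$, whose norm is at least $\frac67$. Hence the spectral subspace of $A$ for $(\frac17,1]$ is spanned by one unit vector $\omega$, with eigenvalue at least $\frac57$. Thus $|\ip r\omega|^2\geq\frac47\Tr p\geq\frac14$. Put $m:=\lceil6\log(1/\e)\rceil$. For $z\in M_r$, the scalar $\lambda:=\ip z\omega/\ip r\omega$ satisfies
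\begin{equation}\label{mix}
|\lambda|\leq2\|z\|_2,\qquad\|A^mz-\lambda A^mr\|_2\lesssim\e^{10}\|z\|_2.
\end{equation}

Let $b\in Q_r$ be a contraction, and set $\zeta:=(1-A)Ab$ and $\xi:=A^m\zeta$. Then $\|\zeta\|\leq2$, and $\|\zeta\|_2\lesssim\e$ by \eqref{Aen}. So $z:=E(\zeta\zeta^*)$ has $\|z\|_2\lesssim\e$. The Schwarz inequality and \eqref{mix} give
\[
E(\xi\xi^*)\leq A^mz\leq C\e+z',\qquad z'=z'^*,\quad\|z'\|_1\lesssim\e^{10}.
\]
If $q$ is the spectral projection of $E(\xi\xi^*)$ for $(2C\e,\infty)$, then $\|q\xi\|_2^2\leq\frac12\|q\xi\|_2^2+\|z'\|_1$, whence $\|q\xi\|_2^2\lesssim\e^{10}$. The same holds on the right. So $\xi$ is within $O(\e^5)$ of a $2C\e$-bounded vector, and $\ip{A(1-A)\xi}{\xi}\lesssim\e^3$. We now have
\[
\ip{(1-A)^3A^{2m+3}b}{b}\lesssim\e^3,\qquad\ip{(1-A)A^{2m+3}b}{b}\lesssim\e^2.
\]
By Cauchy--Schwarz, $\|(1-A)A^{m+2}b\|_2\lesssim\e^{5/4}$.

Take $\hat T:=A^{m+2}$. Telescoping gives $\tn{\hat T-\hat T^2}\lesssim m\e^{5/4}$, $\tn{\hat T-T}\lesssim m\e$ and $\Tr(r-\hat Tr)\lesssim m\e^2$. By \eqref{Aen}, $\ip{\hat T(1-\hat T)b}{b}\lesssim m\e^2$. By \eqref{mix}, $\dist_2(\hat Tb,\C\,\hat Tr)\lesssim\e^{10}$ for contractions $b\in M_r$. For small $\e$, these bounds give all the assertions.
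\end{proof}

\subsection{Averaging over short words}

Let $g\in M^\infty$ be a finite projection. Let $\cG$ be a class of unitaries in the algebras $Q_g$ that is closed under adjoints and under embeddings of extensions over $M$. An \textbf{$n$-word} is a product of at most $n$ elements of $\cG$ lying in a common extension. The next lemma is the circumcenter argument, for an orbit that is only known to be bounded on short words.

\begin{lem}\label{average}
Let $r\in\{2,4\}$, and let $X$ be a finite family in $M_g$ with $\|vXv^*-X\|_r\leq\rho$ for all $n$-words $v$. Then there is a convex combination $Y$ of the families $E(vXv^*)$, with $v$ an $n$-word, such that $\|[u,Y]\|_r\lesssim\rho n^{-1/r}$ for all $u\in\cG$.
\end{lem}

\begin{proof}
We may assume that $\rho>0$. Let $K_j$ be the convex hull of the $E(vXv^*)$ with $v$ a $j$-word, and set
\[
a_j:=\inf_{Y\in K_j}\ \sup\{\|Y-vXv^*\|_r^r:v\text{ an $(n-j)$-word}\}.
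\]
As $a_0\leq\rho^r$, some $j<n$ has $a_j-a_{j+1}\leq\rho^r/n$. Choose $Y\in K_j$ for which the supremum is at most $a_j+\rho^r/n$.

Let $u\in\cG$. By \eqref{free}, $Y':=E(Y+uYu^*)/2$ belongs to $K_{j+1}$. Let $v$ be an $(n-j-1)$-word, placed free from $u$ over $M$. Both $v$ and $u^*v$ are $(n-j)$-words, so Clarkson's inequality gives
\[
\big\|\tfrac12(Y+uYu^*)-vXv^*\big\|_r^r\leq a_j+\rho^r/n-2^{-r}\|[u,Y]\|_r^r.
\]
The expectation onto the extension containing $v$ turns the family on the left into $Y'-vXv^*$. Hence the right side is at least $a_{j+1}$, and $\|[u,Y]\|_r^r\leq2^{r+1}\rho^r/n$.
\end{proof}

\subsection{The approximate Choi--Effros product}

In this subsection and the next two, $T=T_k$ is a $t$-sharp $\e$-system on $p$, where $\frac23\leq\Tr p\leq\frac32$ and $t,\e$ are small. We write $1$ for the unit of $Q_p$, and we set
\[
d:=T1,\qquad\sigma:=t^{160}\e,\qquad n:=\lceil t^{-80}\rceil.
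\]
Let $R$ be the column with entries $k_1,\dots,k_h$, and set $e:=RR^*\in M_p\otimes M_h(\C)$. An element $b\in Q_p$ acts on the left of columns and matrices as $b\otimes1$, so that $Tb=R^*bR$. By (S1), $\|1-d\|_2\leq\e$ and $\|e-e^2\|_2\leq\e$. If $c=Tb$ with $b$ a contraction, then (S2) and \eqref{energy} give
\begin{equation}\label{comm}
\|cR-Rc\|_2\lesssim\e,\qquad\|[c,e]\|_2\lesssim\e.
\end{equation}
Let $\cG$ be the class of unitaries $\exp(iTb)$, where $b$ is a self-adjoint contraction in some $Q_p$.

\begin{lem}\label{CElem}
Let $b\in Q_p$ be a contraction and let $c,c'$ be images of contractions under $T$. Let $v$ be an $n$-word and set $c_v:=Tv$. Then:
\begin{enumerate}
\item $\|T(c^*(b-Tb)c')\|_2\lesssim\sigma$;
\item $\|vev^*-c_vec_v^*\|_4\lesssim t^{40}\e^{1/2}$;
\item $\|c_vec_v^*-e\|_2\lesssim\e$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\theta:=t^{480}$, and define a seminorm on $Q_p$ by
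\[
\delta(z):=\sup_{\|b\|\leq1}\|T(z(b-Tb))\|_2.
\]
We first show that $\delta(c)\lesssim\sigma$. Let $a:=b-Tb$ and $g:=T(ca)$. Then $\|a\|\leq2$, and $\|Ta\|_2$, $\|g-Tg\|_2$ and $\|c-Tc\|_2$ are all $O(\theta\e)$. Set
\[
\Gamma:=T(c^*g)-T(c)^*T(g)=R^*c^*(1-e)gR.
\]
For any $z$, we have $\|(1-e)^{1/2}zR\|_2^2\leq\|z\|_2^2-\|Tz\|_2^2$. This is $O(\e^2)$ for $z=c$ and $O(\theta\e\|g\|_2)$ for $z=g$. Hence $\|\Gamma\|_1\lesssim\e(\theta\e\|g\|_2)^{1/2}$. Since $c^*Tg=T(c^*g)-\Gamma+(c-Tc)^*Tg$, we get
\[
\|g\|_2^2=\ip a{c^*Tg}\lesssim\theta\e\|g\|_2+\theta^{1/2}\e^{3/2}\|g\|_2^{1/2}.
\]
Thus $\|g\|_2\lesssim\theta^{1/3}\e=\sigma$, as claimed.

For (1), note that $T(c^*ac')$ is within $2\delta(c^*)$ of $T(c^*T(ac'))$, and that $\|T(ac')\|_2\leq\delta(c'^*)$.

For contractions $z,z'$, comparing in turn $T(zz'b)$, $T(zT(z'b))$, $T(zT(z'Tb))$ and $T(zz'Tb)$ shows that $\delta(zz')\leq2\delta(z)+\delta(z')$. So $\delta(c^j)\lesssim(j+1)\sigma$. The exponential series gives $\delta(u)\lesssim\sigma$ for $u\in\cG$, and hence $\delta(v^*)\lesssim n\sigma\lesssim t^{80}\e$. It follows that each of $T(v^*c_v)$, $T(c_v^*v)$ and $T(c_v^*c_v)$ is within $O(t^{80}\e)$ of $T(v^*v)=d$ in $2$-norm. Therefore
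\[
\|(v-c_v)R\|_4^2=\|T(|v-c_v|^2)\|_2\lesssim t^{80}\e,
\]
which proves (2).

For (3), let $z:=c_vc_v^*$. The above, applied to $v^*$, gives $\|Tz-1\|_2\lesssim\e$. By \eqref{comm}, $Tz-dz=R^*(zR-Rz)$ has $2$-norm $O(\e)$. So $\|z-1\|_2\lesssim\e$. By \eqref{comm} again, $c_vec_v^*$ is within $O(\e)$ of $RzR^*$, hence of $e$.
\end{proof}

\subsection{Correcting the representation}

\begin{lem}\label{rep}
There are a projection $p'\in M^\infty$ and a column $w=(w_i)_{i\leq h}$, with entries in $pM^\infty p'$, such that
\[
w^*w=p',\qquad\sum_iw_iw_i^*\leq4,\qquad\|w-R\|_2\lesssim\e,
\]
and such that the map $\Psi:Q_p\to Q_{p'}$, $\Psi(b):=w^*bw$, has the following properties for all contractions $b\in Q_p$ and all $u\in\cG$:
\begin{enumerate}
\item $\|\Psi(b)-\Psi(Tb)\|_2\lesssim\sigma$;
\item $\|\Psi(u)\Psi(b)-\Psi(u\,Tb)\|_2\lesssim t^4\e$ and $\|p'-\Psi(u)^*\Psi(u)\|_2\lesssim t^4\e$;
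\item $\|(Tb)w-w\Psi(Tb)\|_2\lesssim\e$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the inequality $\|z\|_4^2\leq\|z\|\,\|z\|_2$ freely. By Lemma \ref{CElem}, $\|vev^*-e\|_4\lesssim\e^{1/2}$ for all $n$-words $v$. Apply Lemma \ref{average} with $r=4$, regarding $M_p\otimes M_h(\C)$ as a corner of $M^\infty$. We obtain a convex combination $\sum_\alpha s_\alpha E(v_\alpha ev_\alpha^*)$ that commutes with $\cG$ up to $O(t^{20}\e^{1/2})$ in $4$-norm. Set
\[
G:=\sum_\alpha s_\alpha E(c_\alpha ec_\alpha^*),\qquad c_\alpha:=Tv_\alpha.
\]
Then $0\leq G\leq1$ and, by Lemma \ref{CElem},
\[
\|G-e\|_2\lesssim\e,\qquad\|[u,G]\|_4\lesssim t^{20}\e^{1/2}\quad(u\in\cG).
\]
The diagonal entries of $e$ add up to $d$, so those of $G$ add up to at most $1$.

As $\|G-G^2\|_2\lesssim\e$, the spectral projection of $G$ for $[\frac14,\frac34]$ has trace $O(\e^2)$. So there is an interval $[s,s+t^{16})\subseteq[\frac14,\frac34]$ whose spectral projection has trace $O(t^{16}\e^2)$. Let $f:=1_{[s,1]}(G)$. Then $f\leq4G$ and $|f-G|\leq4(G-G^2)$, so $\|f-e\|_2\lesssim\e$.

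Fix a smooth function $\chi_0:\mathbf R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and put $\chi(x):=\chi_0((x-s)/t^{16})$. The Fourier transform of $\chi'$ has $L^1$-norm $O(t^{-16})$. By Duhamel's formula, $\|[u,\chi(G)]\|_4\lesssim t^{-16}\|[u,G]\|_4$. Also $\|f-\chi(G)\|_4\lesssim t^4\e^{1/2}$. We conclude that
\begin{equation}\label{L4}
\|[u,f]\|_4\lesssim t^4\e^{1/2}\qquad(u\in\cG).
\end{equation}

The column $B:=fR$ satisfies
\[
\|B-R\|_2+\|B^*B-p\|_2+\|BB^*-f\|_2\lesssim\e.
\]
Its polar part $w^{0}$ is therefore within $O(\e)$ of $R$, and $\Tr(f-w^{0}w^{0*})\lesssim\e^2$. Since $M^\infty$ is a II$_\infty$ factor, we can extend $w^{0}$ to a partial isometry $w$ with $ww^*=f$. Let $p':=w^*w$. Then $\|w-R\|_2\lesssim\e$, and $f\leq4G$ gives $\sum w_iw_i^*\leq4$.

For (1), put $a:=b-Tb$. Place $a$ and two copies $(c_\alpha)$, $(c'_\beta)$ of our family in three extensions that are free over $M$. By \eqref{free} and Lemma \ref{CElem}(1),
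\[
\|\Psi(a)\|_2^2=\Tr(fafa^*)\leq16\Tr(GaGa^*)=16\sum_{\alpha,\beta}s_\alpha s_\beta\|T(c_\alpha^*ac'_\beta)\|_2^2\lesssim\sigma^2.
\]
With $c:=Tb$, \eqref{comm} gives $\|(1-f)cf\|_2\lesssim\e$, which is (3). Finally, \eqref{L4} and H\"older's inequality give
\[
\|\Psi(u)\Psi(c)-\Psi(uc)\|_2\leq\|fu(1-f)\|_4\|(1-f)cf\|_4\lesssim t^4\e
\]
and $\|p'-\Psi(u)^*\Psi(u)\|_2=\|(1-f)uf\|_4^2\lesssim t^8\e$. Together with (1), this proves (2).
\end{proof}

\subsection{Correcting the operator}

Put $\eta:=t\e$, and keep $p'$, $w$ and $\Psi$ from Lemma \ref{rep}.

\begin{lem}\label{tuple}
There are a symmetric family $y$ in $M_{p'}$ with $\sum y_j^*y_j\leq4$ and a scalar $\lambda=1+O(\e)$ such that $\Theta:=\lambda^{-1}T_y$ satisfies $\tn{\Theta-T}\lesssim\e$ and, for all contractions $Z\in Q_{p'}$:
\begin{enumerate}
\item $\|[y,\Theta Z]\|_2\lesssim\eta$;
\item $\|Z-\Theta Z\|_2\lesssim\|[y,Z]\|_2+\eta$;
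\item $\dist_2(\Theta Z,\C p')\lesssim\eta$ if $Z\in M_{p'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cV(Q)$ be the image under $\Psi$ of the unit ball of $Q_p$. This set is convex and closed under adjoints, and it contains $p'$. Let $x$ be the symmetric family $x_{ij}:=w_i^*w_j$. Then
\begin{equation}\label{Tx}
T_x(Z)=\Psi\Big(\sum_iw_iZw_i^*\Big)\in4\,\cV(Q)\qquad(\|Z\|\leq1).
\end{equation}
In particular, $\sum x_{ij}^*x_{ij}\leq4$, so $\|[x,Z]\|_2\leq4\|Z\|_2$. By \eqref{kraus}, $\tn{T_x-T^2}\lesssim\e$. For $c=Tb$, we have
\[
[x_{ij},\Psi(c)]=w_i^*(w_j\Psi(c)-cw_j)+(c^*w_i-w_i\Psi(c^*))^*w_j.
\]
So parts (1) and (3) of Lemma \ref{rep} give $\|[x,Z]\|_2\lesssim\e$ for all $Z\in\cV(Q)$.

Let $\cG'$ be the class of unitaries $U\in Q_{p'}$ with $\Psi(u)=U|\Psi(u)|$ for some $u\in\cG$. Each $u$ has such a $U$, and $\cG'$ is closed under adjoints. By Lemma \ref{rep}(2), $\|U-\Psi(u)\|_2\lesssim t^4\e$, and multiplication by $U$ on either side moves $\cV(Q)$ into its $O(t^4\e)$-neighbourhood. Put $\ell:=\lceil t^{-2}\rceil$. For $\ell$-words $U,U'$ in $\cG'$, it follows that
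\begin{equation}\label{stay}
\dist_2(UZU',\cV(Q))\lesssim t^2\e\qquad(Z\in\cV(Q)).
\end{equation}
In particular, $\|[x,U]\|_2\lesssim\e$. Lemma \ref{average}, now with $r=2$, gives
\[
y=\sum_\alpha s_\alpha E(U_\alpha xU_\alpha^*)\quad\text{with}\quad\|[y,\Psi(u)]\|_2\lesssim\eta\quad(u\in\cG),
\]
where the $U_\alpha$ are $\ell$-words. The family $y$ is symmetric, $\sum y_{ij}^*y_{ij}\leq4$, and $\|y-x\|_2\lesssim\e$. Hence $\tn{T_y-T}\lesssim\e$.

Let $\mu<\infty$ be the supremum of $\|[y,\Psi(b)]\|_2$ over all $Q$ and all contractions $b\in Q_p$. Write $Tb=c_1+ic_2$ with $c_j$ self-adjoint. Each $\sin c_j$ is a combination of two elements of $\cG$, and $\|c_j-\sin c_j\|\leq\frac16$. With Lemma \ref{rep}(1), this gives $\mu\leq C\eta+\mu/3$. Thus
\begin{equation}\label{yV}
\|[y,Z]\|_2\lesssim\eta\qquad(Z\in\cV(Q)).
\end{equation}

Let $Z\in Q_{p'}$ be a contraction. Place $Q$ and two copies $(U_\alpha)$, $(U'_\beta)$ of our words freely over $M$. By \eqref{free},
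\[
T_y(Z)=\sum_{\alpha,\beta}s_\alpha s_\beta\,E_Q\big(U_\alpha\,T_x(U_\alpha^*ZU'_\beta)\,U_\beta'^*\big).
\]
Since $E_Q$ commutes with $\Psi$, \eqref{Tx} and \eqref{stay} show that $T_y(Z)$ is within $O(\eta)$ of $4\,\cV(Q)$. By \eqref{yV}, $\|[y,T_yZ]\|_2\lesssim\eta$.

For a contraction $b\in M_p$, sharpness puts $Tb$ within $\sigma$ of a bounded multiple of $T1$. By Lemma \ref{rep}(1), $\Psi(b)$ is then within $O(\sigma)$ of a multiple of $\Psi(1)=p'$. So $\dist_2(T_yZ,\C p')\lesssim\eta$ when $Z\in M_{p'}$. In particular, $D:=T_y(p')$ satisfies $\|D-\lambda p'\|_2\lesssim\eta$ for $\lambda:=\Tr D/\Tr p'$. Since $\tn{T_y-T}\lesssim\e$ and $\|p-p'\|_2\lesssim\e$, we have $\lambda=1+O(\e)$. This proves (1) and (3). For (2), observe that
\[
DZ+ZD-2T_yZ=\sum_{i,j}[y_{ij}^*,[y_{ij},Z]].
\]
The right side has $2$-norm at most $4\|[y,Z]\|_2$, and the left side is within $O(\eta)$ of $2\lambda(Z-\Theta Z)$.
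\end{proof}

\begin{lem}\label{heat}
There is a unital $\e'$-system $T'$ on $p'$ with $\e'\lesssim\eta\log(1/\eta)$ and $\tn{T'-T}\lesssim\e+(\eta\log(1/\eta))^{1/2}$.
\end{lem}

\begin{proof}
Let $\beta:=(p'-D/16)^{1/2}$, where $D=T_y(p')$, and let $S(Z):=\frac1{16}T_y(Z)+\beta Z\beta$. Then $S$ is unital and comes from a symmetric family. Since $D/16\leq\frac14$, we have $\frac12\leq S\leq1$ on $L^2(Q_{p'})$. Moreover,
\[
\|[\beta,Z]\|_2\lesssim\|[D,Z]\|_2\lesssim\|[y,Z]\|_2.
\]
So, by \eqref{energy}, the form $\cE(Z):=\ip{(1-S)Z}Z$ is comparable to $\|[y,Z]\|_2^2$.

For a contraction $Z$, Lemma \ref{tuple} gives
\begin{align*}
\cE(Z)&=\ip{(1-S)Z}{Z-\Theta Z}+\ip{(1-S)Z}{\Theta Z}\\
&\lesssim\|(1-S)Z\|_2\,(\cE(Z)^{1/2}+\eta)+\cE(Z)^{1/2}\eta.
\end{align*}
Hence $\cE(Z)\leq K(\|(1-S)Z\|_2^2+\eta^2)$ for an absolute constant $K>1$, and so
\[
\cE(SZ)\leq\cE(Z)-\|(1-S)Z\|_2^2\leq(1-1/K)\,\cE(Z)+\eta^2.
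\]
With $m:=\lceil2K\log(1/\eta)\rceil$, iteration gives $\cE(S^mZ)\lesssim\eta^2$. Set $T':=S^{2m}$. Then
\[
\ip{T'(1-T')Z}Z\leq2m\,\cE(S^mZ)\lesssim m\eta^2,
\]
which is (S2). Parts (2) and (3) of Lemma \ref{tuple}, applied to $T'Z$, give (S3).

Finally, $Z_1:=(T'-\Theta)Z$ has $\|Z_1\|\lesssim1$ and $\cE(Z_1)\lesssim\eta^2$. So both $T'$ and $\Theta$ fix $Z_1$ up to $O(m\eta)$. Both maps are self-adjoint, whence $\|Z_1\|_2^2=\ip{(T'-\Theta)Z_1}Z\lesssim m\eta$. Combine this with $\tn{\Theta-T}\lesssim\e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{halve}]
Apply Lemma \ref{heat} to the system $\hat T$ of Lemma \ref{sharpen}, so that $\eta=\e^{1+1/2400}\log(1/\e)$. For small $\e$, we get $\e'\leq\e/2$ and $\tn{T-T'}\leq\e^{1/3}$.
\end{proof}

\section{Property (T)}

\subsection{From systems to subfactors}

\begin{thm}\label{exact}
For every $\delta>0$ there is $\e>0$, independent of $M$, with the following property. If $T$ is a unital $\e$-system on $1_M$, then there is an irreducible subfactor $P\subseteq M$ with property (T) such that
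\[
\|Tb-E_{P'\cap Q}(b)\|_2\leq\delta
\]
for every extension $Q$ and every contraction $b\in Q$.
\end{thm}

\begin{proof}
Starting from $T_0:=T$, Proposition \ref{halve} gives unital $2^{-j}\e$-systems $T_j$ on projections $p_j$, with $\tn{T_j-T_{j+1}}\leq(2^{-j}\e)^{1/3}$. It applies at each stage because $p_j=T_j(1)$ stays within $O(\e^{1/3})$ of $1_M$. So $p_j$ converges to a projection $p$, and $T_j$ converges in $\tn\cdot$ to a map $F$ with $\tn{F-T}\lesssim\e^{1/3}$. This map is completely positive, self-adjoint on $L^2$ and idempotent, and $F(1)=p$. Therefore its restriction to $Q_p$ is the trace-preserving conditional expectation onto a von Neumann subalgebra $C(Q)$. These subalgebras increase with $Q$, and $C(M)=\C p$ by (S3). Define
\[
P_0:=\{a\in M_p: a\text{ commutes with }C(Q)\text{ for every }Q\}.
\]

\noindent\textbf{Claim.} If $l$ is a finite family in $M_p$ and $\|[l,u]\|_2\leq\rho$ for all unitaries $u$ in all the $C(Q)$, then $\|l-E_{P_0}(l)\|_2\leq\rho$.

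\noindent\textbf{Proof of Claim.} Let $l'$ be the element of least $2$-norm in the closed convex hull of the $E(ulu^*)$. Then $\|l-l'\|_2\leq\rho$. By \eqref{free}, the hull is invariant under each contraction $E(u\,\cdot\,u^*)$. Hence $E(ul'u^*)=l'$, which forces $ul'u^*=l'$. So $l'$ lies in $P_0$, proving the claim.

Write $T_j=T_{k^j}$. If $u\in C(Q)$ is unitary, then $\|u-T_ju\|_2\leq\tn{F-T_j}$. By \eqref{energy}, $\|[k^j,u]\|_2\to0$ uniformly in $u$ and $Q$. Also $\|k^j-pk^jp\|_2\to0$. The claim shows that the families $l^j:=E_{P_0}(pk^jp)$ satisfy $\|k^j-l^j\|_2\to0$. By \eqref{kraus}, $\tn{T_{l^j}-F}\to0$. Since $T_{l^j}(b)-T_{l^j}(p)b=\sum_i(l^j_i)^*[b,l^j_i]$, we obtain
\begin{equation}\label{gap}
\|b-Fb\|_2\leq\|[l^j,b]\|_2+2\tn{T_{l^j}-F}
\end{equation}
for all contractions $b\in Q_p$. In particular, $P_0'\cap Q_p=C(Q)$. Thus $P_0$ is irreducible in $M_p$, and so it is a II$_1$ factor.

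Let $\xi$ be a tracial vector in a $P_0$-$P_0$ correspondence $H$. Take the algebra given by Fact \ref{semi} and amalgamate it with $M_p$ over $P_0$. This embeds $H$ into some $L^2(Q_p)$, up to the normalization of the trace, and sends $\xi$ to an operator of norm at most $2$. If $j$ is large and $\xi$ almost commutes with the finite family $l^j\subseteq P_0$, then \eqref{gap} shows that this operator is close to a $P_0$-central element. Projecting onto $H$ gives a central vector close to $\xi$. So $P_0$ has property (T).

It remains to move $P_0$ into $M$. Identify $Q^\infty$ with $Q_p\ovt B(\ell^2)$, using matrix units in $M^\infty$ whose first diagonal entry is $p$. Choose a projection $q\in P_0\ovt B(\ell^2)$ with $\Tr q=1$ and either $q\leq p$ or $q\geq p$. Then $q$ is close to $1_M$ in $2$-norm, so there is a partial isometry $z\in M^\infty$, close to $q$, with $z^*z=q$ and $zz^*=1_M$. Here ``close'' means within an error that tends to $0$ with $\e$. Set $P:=z(P_0\ovt B(\ell^2))z^*$. This is an amplification of $P_0$, so it has property (T), and $P'\cap Q=z(C(Q)\otimes1)z^*$. In particular, $P$ is irreducible in $M$, and the unit balls of $P'\cap Q$ and $C(Q)$ are uniformly close. Put $F':=E_{P'\cap Q}$. For a contraction $b\in Q$,
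\[
\|(F-F')b\|_2^2=\ip{(F-F'F)b}b+\ip{(F'-FF')b}b,
\]
and both terms are small. This proves the theorem.
\end{proof}

\subsection{Lifting from ultraproducts}

\begin{thm}\label{lift}
Let $(M_i)_{i\in I}$ be II$_1$ factors, let $\cU$ be an ultrafilter on $I$, and let $N\subseteq\prod_\cU M_i$ be an irreducible subfactor with property (T). Then $\cU$-almost every $M_i$ has an irreducible subfactor $P_i$ with property (T). If $\cU$ is countably incomplete, then the $P_i$ can be chosen so that:
\begin{enumerate}
\item $N'\cap\prod_\cU Q_i=\prod_\cU(P_i'\cap Q_i)$ for all tracial extensions $Q_i\supseteq M_i$;
\item $N\subseteq\prod_\cU P_i$;
\item if $B_i\subseteq M_i$ are von Neumann subalgebras with $N\subseteq\prod_\cU B_i$, then $\prod_\cU P_i\subseteq\prod_\cU B_i$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $u$ and $\kappa$ from Fact \ref{CJ}, and put $\rho:=1-\kappa$. Lift $u$ to tuples $u^i$ of unitaries in $M_i$, and set $S_i:=S_{u^i}$. For any extensions $Q_i$, the space $L^2(\prod_\cU Q_i)$ is an $N$-$N$ correspondence. On it, $\|S_u^j-S_u^{j'}\|\leq\rho^j$ for $j\leq j'$, and $S_u^j$ is within $\rho^j$ of the expectation onto $N'\cap\prod_\cU Q_i$.

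Let $I_n$ be the set of $i$ such that
\begin{itemize}
\item $\tn{S_i^j-S_i^{j'}}\leq2\rho^j$ whenever $1\leq j\leq j'\leq2n$, and
\item $\|S_i^nb-\tau(b)\|_2\leq2\rho^n$ for all contractions $b\in M_i$.
\end{itemize}
Then $I_n\in\cU$. Otherwise, one of these finitely many conditions fails for $\cU$-almost every $i$, and the ultraproduct of the witnesses contradicts the previous paragraph or the irreducibility of $N$. For $i\in I_n$ and $n$ large, $S_i^n$ is a unital $\sqrt{2\rho^n}$-system on $1_{M_i}$. Theorem \ref{exact} now gives the first assertion.

If $\cU$ is countably incomplete, choose $n(i)\to_\cU\infty$ with $i\in I_{n(i)}$ for $\cU$-almost every $i$. Let $P_i$ be given by Theorem \ref{exact} for $S_i^{n(i)}$, with errors tending to $0$ along $\cU$. For each $j$, the ultraproduct of the maps $E_{P_i'\cap Q_i}$ is within $2\rho^j$ of $S_u^j$ on the unit ball of $\prod_\cU Q_i$. Letting $j\to\infty$ proves (1).

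Given subalgebras $B_i\subseteq M_i$, set $Q_i:=M_i*_{B_i}(B_i\ovt L(\Z))$, and let $v_i$ be the canonical generator of $L(\Z)$. Then $\|[a,v_i]\|_2^2=2\|a-E_{B_i}(a)\|_2^2$ for $a\in M_i$. So the commutant of $v:=(v_i)^\bullet$ in $\prod_\cU M_i$ is $\prod_\cU B_i$. By (1), $v$ commutes with $N$ if and only if it commutes with $\prod_\cU P_i$. This proves (3), and taking $B_i=P_i$ proves (2).
\end{proof}

The following finitary form is the closest in appearance to Shalom's theorem.

\begin{cor}
Let $N$, $u=(u_1,\dots,u_k)$ and $\kappa$ be as in Fact \ref{CJ}. For every $\delta>0$, there are $\e>0$ and a finite set $W\subseteq\mathbb F_k$ with the following property. Suppose that $v$ is a $k$-tuple of unitaries in a II$_1$ factor $M$ such that:
\begin{enumerate}
\item $|\tau(w(v))-\tau(w(u))|\leq\e$ for all $w\in W$;
\item $\kappa\|b-\tau(b)\|_2^2\leq\ip{(1-S_v)b}b+\e$ for all contractions $b\in M$.
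\end{enumerate}
Then $M$ has an irreducible subfactor $P$ with property (T) such that $\dist_2(v_j,P)<\delta$ for all $j$.
\end{cor}

\begin{proof}
A sequence of counterexamples, with $\e\to0$ and $W$ exhausting $\mathbb F_k$, defines an irreducible embedding of $N$ into an ultraproduct. This contradicts Theorem \ref{lift}(2).
\end{proof}

\section{Axiomatizable and local classes}

\subsection{An elementary class}

Let $\mathcal K$ be the class of II$_1$ factors that have no irreducible subfactor with property (T).

\begin{thm}\label{axiom}
The class $\mathcal K$ is $\forall\exists$-axiomatizable. In particular, having an irreducible property (T) subfactor is preserved by elementary equivalence.
\end{thm}

\begin{proof}
By the usual tests, it suffices to show that $\mathcal K$ is closed under ultraproducts and under existentially closed substructures, which include ultraroots. Closure under ultraproducts is the first assertion of Theorem \ref{lift}.

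Suppose that $M$ is existentially closed in $Q\in\mathcal K$. Then $M$ is a II$_1$ factor. If $N\subseteq M$ is irreducible and has property (T), then Fact \ref{CJ} gives
\[
\kappa\|b-\tau(b)\|_2^2\leq\ip{(1-S_u)b}b
\]
for all contractions $b\in M$. This is a universal condition with parameters $u$, so it also holds in $Q$. Then $N$ is irreducible in $Q$, a contradiction.
\end{proof}

\subsection{Consequences}

A II$_1$ factor is \textbf{pseudomatricial} if it is elementarily equivalent to an ultraproduct of matrix algebras.

\begin{cor}\label{contains}
Suppose that the II$_1$ factor $M$ is elementarily equivalent to a property (T) factor, or that it is pseudomatricial. Then $M$ contains an irreducible subfactor with property (T).
\end{cor}

\begin{proof}
The first case is immediate from Theorem \ref{axiom}. For the second, it suffices to embed $L(\SL_3(\Z))$ irreducibly into each II$_1$ factor of the form $\prod_\cU M_{n_i}(\C)$. The idea of using irreducible representations of Kazhdan groups here is due to Popa; see \cite{Pet}.

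Choose primes $q_i$ with $q_i^2+q_i\leq n_i$ and $(q_i^2+q_i)/n_i\to_\cU1$. The group $\SL_3(\Z)$ acts $2$-transitively on the projective plane over $\mathbb F_{q_i}$. It therefore acts irreducibly on the functions with sum zero, which form a space of dimension $q_i^2+q_i$. Add trivial summands to reach dimension $n_i$. A fixed nontrivial element has at most $q_i+2$ fixed points once $q_i$ is large, so the normalized characters converge to the regular character. We obtain an embedding of $L(\SL_3(\Z))$. It is irreducible by Schur's lemma and property (T), applied to the conjugation representations.
\end{proof}

The next corollary contains Theorems 1.1 and 1.2 of \cite{Pet}, which are the case $M_1=\C$ and $M_2=L(\mathbb F_n)$.

\begin{cor}
Let $M_1$ be any finite factor and let $M_2$ be a II$_1$ factor with the Haagerup property. Then $M_1\ovt M_2$ is not pseudomatricial and is not elementarily equivalent to any property (T) factor.
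\end{cor}

\begin{proof}
By Corollary \ref{contains}, it suffices to show that $M:=M_1\ovt M_2$ belongs to $\mathcal K$. This is a standard argument, going back to \cite{CJ}. Suppose that $P\subseteq M$ has property (T). Let $\phi_\alpha$ be $L^2$-compact, trace-preserving, unital completely positive maps on $M_2$ that converge pointwise to the identity. By \cite[Proposition 4.1]{Po1}, the maps $\mathrm{id}\otimes\phi_\alpha$ converge uniformly on the unitaries of $P$. By compactness and Popa's intertwining theorem \cite[Theorem 2.1]{Po2}, a corner of $P$ embeds into $M_1$ inside $M$. By \cite[Lemma 3.5]{Va}, a corner of $M_2$ then embeds into $P'\cap M$, so $P$ is not irreducible.
\end{proof}

We used the irreducibility of $N$ in two places: to sharpen a system in Lemma \ref{sharpen}, and to normalize $T_y$ by a scalar in Lemma \ref{tuple}. Our results do not cover property (T) subfactors with diffuse relative commutant. In that case one must allow the $P_i$ to be finite-dimensional, as the example of $\mathcal R^\cU$ shows.

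\begin{question}
Is every property (T) subfactor of $\prod_\cU M_i$ contained in an ultraproduct of property (T) von Neumann subalgebras of the $M_i$, possibly with center or of type I?
\end{question}

\end{document}
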